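# Edge universality and the optimal rate of strong convergence for polynomials in Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a noncommutative polynomial with matrix coefficients, evaluated at sub-Gaussian Wigner matrices of size $N$. We prove that its norm converges to the free limit at rate $N^{-2/3}$, up to a logarithm, with no assumption on $P$. For self-adjoint $P$ we determine the local statistics at every spectral edge where the limiting distribution has bounded density. The density then vanishes like a square root, and the eigenvalues converge to a finite superposition of Airy processes with $\beta\in\{1,2,4\}$. If $E$ is the top edge and $E-P$ is irreducible, the density condition is automatic and the largest eigenvalue has a Tracy–Widom law.

## 1. Introduction

Lenczewski [Le] identified the limiting joint distribution of the blocks of a Gaussian matrix with block-constant variances, and realized it on a Fock space. When the block sizes are fixed multiples of $N$, polynomials in such blocks are instances of a general model: a polynomial $P(X)$ with matrix coefficients in independent $N\times N$ Wigner matrices. Its limit is $P(s)$, where $s$ is a free semicircular family. We ask how accurately this operator predicts the extreme eigenvalues, and what the law of the error is.

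### Previous results

- Haagerup and Thorbjørnsen [HT] proved $\|P(X)\|\to\|P(s)\|$ for GUE matrices. Anderson [An] proved it for Wigner matrices.
- For general $P$, the best known rate for the upper bound is $N^{-1/2+o(1)}$, for Gaussian matrices. It is due to Parraud [Pa] and to Chen, Garza-Vargas and van Handel [CGH].
- Fronk, Krüger and Nemish [FKN] obtained square-root edges and the rate $N^{-2/3+o(1)}$ for scalar quadratic polynomials, apart from some reducible cases.
- Beyond special models, edge universality is known for small perturbations of a single matrix [FG] and for correlated matrices satisfying a flatness condition [AEKS]. Flatness fails for linearizations of polynomials.
- Guionnet, Huang and Wang [GHW], building on [EKN], recently proved bulk universality for noncomposite scalar polynomials outside a finite set of energies. They leave the edge open.

The optimal rate is raised as a problem in [CGH]. The survey [vH] asks whether the Tracy–Widom scale and edge statistics hold outside degenerate situations. We answer both questions for Wigner matrices.

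### The model

Fix signs $\theta_1,\dots,\theta_r\in\{\pm1\}$. Let $X_1,\dots,X_r$ be Hermitian $N\times N$ random matrices with $X_a^T=\theta_aX_a$. We assume that the vectors $\xi_{ij}=(\sqrt N X_a(i,j))_{a\le r}$, $i\le j$, are independent and centred, and that
$$\mathbb E\exp(|\xi_{ij}|^2/C_0)\le2\quad(i\le j),\qquad \mathbb E\,\xi_{ij}\xi_{ij}^*=I_r\quad(i<j).$$

This covers independent real Wigner matrices. It covers complex Wigner matrices with $\mathbb E X(i,j)^2=0$ for $i\ne j$, written as $(X'+X'')/\sqrt2$ with signs $+1$ and $-1$. It covers real and complex Ginibre matrices in the same way.

Let $X_0$ be GOE, let $X_1,X_2,X_3$ be independent imaginary antisymmetric Gaussian matrices, and let $\varsigma_a$ be the Pauli matrices. The GOE, GUE and GSE are
$$X_0,\qquad \frac{X_0+X_1}{\sqrt2},\qquad \frac12\Big(1\otimes X_0+\sum_{a=1}^3\varsigma_a\otimes X_a\Big),\tag{1}$$
of sizes $n=N,N,2N$. For $\beta=1,2,4$ respectively, $\mathrm{Ai}_\beta$ denotes the limit of the point process $\{n^{2/3}(\lambda_i-2)\}$ [TW, AGZ]. Every point of $\mathrm{Ai}_4$ is double. The law of the largest point is $\mathrm{TW}_\beta$.

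Let $P\in M_D(\mathbb C)\langle x_1,\dots,x_r\rangle$ have degree at most $q$, where $q\ge1$. Put $p=P(s)$, where $s$ is a free semicircular family with trace $\tau$.

### Results

**Theorem 1 (rate of strong convergence).** There are $C,c>0$, depending only on $r,q,D,C_0$, such that for all $N$ and $0<\delta\le1$,
$$\mathbb P\big(\|P(X)\|>(1+\delta)\|p\|\big)\le CNe^{-cN\delta^{3/2}}.$$
If $P=P^*$, the same bound, with constants depending on $P$, holds for the event $\operatorname{spec}P(X)\not\subset\operatorname{spec}p+[-\delta,\delta]$. For every fixed $P$,
$$-O_{\mathbb P}(N^{-2/3})\le\|P(X)\|-\|p\|\le O_{\mathbb P}\big((N^{-1}\log N)^{2/3}\big).$$

Now let $P=P^*$, and let $\mu$ be the spectral measure of $p$ under $\operatorname{Tr}_D\otimes\tau$. A *right edge* is a point $E\in\operatorname{spec}p$ such that some interval $(E,E']$ misses $\operatorname{spec}p$. Left edges are handled by passing to $-P$. Call the edge *soft* if
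$$\int\frac{d\mu(x)}{|E-x|}<\infty .$$

The Cauchy transform of $\mu$ is algebraic [SS]. By its Puiseux expansion, an edge that is not soft is an atom of $\mu$ or a point where the density tends to infinity. An example is the edge $0$ of $-x_1^2$.

**Theorem 2 (edge universality).** Let $E$ be a soft right edge, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $P(X)$ below $E'$. There are finitely many independent processes $\Xi_j\sim\mathrm{Ai}_{\beta_j}$, and a finite nonempty family of pairs $(j(\alpha),c_\alpha)$ with $c_\alpha>0$, such that the following hold.

1. As $x\downarrow0$, $\ \mu([E-x,E])\sim\frac2{3\pi}\big(\sum_\alpha c_\alpha^{-3/2}\big)x^{3/2}$.
2. For every $k$, the vector $\big(N^{2/3}(\lambda_i-E)\big)_{i\le k}$ converges in law to the $k$ largest points, counted with multiplicity, of
$$\Xi=\bigcup_\alpha c_\alpha\,\Xi_{j(\alpha)} .$$

These data depend only on $P$, $E$ and the signs $\theta_a$. For a polynomial in complex Wigner matrices, all $\beta_j$ equal $2$.

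Both independent and repeated components occur, as $\operatorname{diag}(x_1-2,\,2x_1-4,\,x_2-2)$ shows.

Call a square matrix polynomial *irreducible* if it is not invertible over the free algebra and is not a product of two non-invertible square matrix polynomials.

**Theorem 3 (Tracy–Widom law).** Let $E=\max\operatorname{spec}p$, and suppose that $E-P$ is irreducible. Then $E$ is soft, and for some $c>0$ and $\beta\in\{1,2,4\}$,
$$c^{-1}N^{2/3}\big(\lambda_{\max}(P(X))-E\big)\Longrightarrow\mathrm{TW}_\beta .$$
For complex Wigner matrices, $\beta=2$. For real Wigner matrices and real coefficients, $\beta=1$.

The hypotheses are easy to verify in two large classes.

- Let $D=1$, and suppose the top-degree part of a nonconstant $P$ is not a product of two nonconstant polynomials. Then $E-P$ is irreducible for every $E$. This holds for $x_1x_2+x_2x_1$, and for a generic self-adjoint polynomial of any degree in at least two variables.
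- Let $P=B_0+\sum_{a\ge1} B_ax_a$ with $\sum_{a\ge1}B_a^2>0$. For $z$ above the spectrum, the positive matrix $m=(\mathrm{id}\otimes\tau)(z-p)^{-1}$ satisfies $m^{-1}=z-B_0-\sum B_amB_a$. Hence $\operatorname{Tr}(m\sum B_a^2)\le\operatorname{Tr}(z-B_0)$, and the top edge is soft. This includes every block variance profile without a zero row.

We do not treat growing $D$, heavier tails, or limit laws at edges that are not soft.

### Method

We expand high moments exactly over diagrams whose edges carry a finite-dimensional transfer operator. Chebyshev approximation bounds the spectral radius of this operator for every $P$, which gives Theorem 1. A positivity argument then classifies its critical part at a soft edge. No local law is used.

The reduction of edge moments to trivalent diagrams follows the tradition of [So, Ok, FS]; see also [LZ]. Linearization comes from [HT, An]. The factorization (5) is in the spirit of Lehner [Lh] and of the non-backtracking operators of Bordenave and Collins [BC]. The factorization theory of [HKV] was also used in [GHW].

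## 2. Linearization

Unless stated otherwise, we assume from now on that $P=P^*$ and $\operatorname{spec}p\subset[0,1]$.

For a word $w=w_1\cdots w_\ell$ in the letters $1,\dots,r$, let $\bar w$ be its reversal. For a tuple $K$ of $d\times d$ matrices, write $K_w=K_{w_1}\cdots K_{w_\ell}$ and $K(x)=\sum K_a\otimes x_a$. Define $X_w$ and $\theta_w$ in the same way. Put
$$|K|_\ell^2=\sum_{|w|=\ell}\|K_w\|_{\rm HS}^2,\qquad\rho(K)=\lim_{\ell\to\infty}|K|_\ell^{2/\ell}.$$

Thus $\rho(K)$ is the spectral radius of $\Phi(B)=\sum K_aBK_a^*$. If $\rho(K)<\rho_*$, conjugation by the square root of $\sum_\ell\rho_*^{-\ell}\Phi^\ell(1)$ gives a similar tuple with
$$\textstyle\sum_aK_aK_a^*\le\rho_*,\qquad |K|_\ell^2\le d\rho_*^\ell.\tag{2}$$

Write $P=\sum P_wx_w$. On $\mathbb C^D\otimes\operatorname{span}\{e_w:|w|\le q\}$, let $N_a$ send $e_w$ to $e_{aw}$, or to $0$ if $|w|=q$. Put $\Lambda=1-\sum N_ax_a$ and
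$$\widehat L=\begin{pmatrix}0&\Lambda^*\\ \Lambda&0\end{pmatrix}=A_0-\sum_aA_ax_a,\qquad b=\begin{pmatrix}\frac12\sum_wP_w^*\otimes e_w\\ 1\otimes e_\emptyset\end{pmatrix},\qquad J=bb^*.$$
The size $d$ of $\widehat L$ depends only on $r,q,D$. Its inverse is a polynomial of degree at most $q$, and $b^*\widehat L^{-1}b=P$.

Set $L(z;x)=\widehat L(x)-J/z$ and $R=\widehat L(s)^{-1}$. For $z\in\widehat{\mathbb C}\setminus[0,1]$,
$$G(z):=L(z;s)^{-1}=R+Rb(z-p)^{-1}b^*R.\tag{3}$$
Define
$$M(z)=(\mathrm{id}\otimes\tau)G(z),\qquad K_a(z)=M(z)A_a .$$

Realize $s_a=l_a+l_a^*$ on the full Fock space, with $l_ae_w=e_{aw}$, and write $Ge_\emptyset=\sum G_w\otimes e_w$. The compression of $L$ to the words ending in $a$ is a copy of $L$. Hence the equation $LGe_\emptyset=e_\emptyset$ gives $G_{wa}=G_wA_aM$. Together with its vacuum component, this yields
$$G_w=K_wM,\qquad M^{-1}=A_0-J/z-\textstyle\sum_aA_aMA_a.\tag{4}$$
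Consequently
$$ML(z;x)=1-K(x)+\textstyle\sum_aK_a^2,\qquad ML(z;s)=(1-K(l^*))(1-K(l)).\tag{5}$$

Let $\mathfrak g(z)=\log|2z-1+2\sqrt{z(z-1)}|>0$ be the Green function of the complement of $[0,1]$.

**Lemma 4.** The tuple $K(z)$ is holomorphic on $\widehat{\mathbb C}\setminus[0,1]$ and has the following properties.

- **(K1)** $K_w(\infty)=0$ for $|w|>q$.
- **(K2)** For all tuples $Y$ of $n\times n$ matrices, $\det(1-K(Y)+\sum K_a^2)=c(z)^n\det(1-P(Y)/z)$, where $c$ is holomorphic and nowhere zero.
- **(K3)** $\rho(K(z))\le e^{-2\mathfrak g(z)/q}$.

*Proof.* (K1) follows from (4) and $G(\infty)=R$. (K2) follows from (5) and $\det\widehat L(Y)=(\det A_0)^n$.

The Chebyshev series of $(z-x)^{-1}$ on $[0,1]$, truncated at degree $j$, has error $O_z(e^{-j\mathfrak g(z)})$. By (3), $G(z)$ lies within $O_z(e^{-j\mathfrak g(z)})$ of a polynomial in $s$ of degree at most $q(j+2)$. Applied to $e_\emptyset$, such a polynomial has no components on longer words. Since $M$ is invertible, (4) gives $|K|_\ell=O_z(e^{-\ell\mathfrak g(z)/q})$. ∎

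Sections 3 and 4 use only these three properties.

## 3. The diagram expansion

Put $\mathcal M_n=\operatorname{Tr}P(X)^n-N\int x^nd\mu$. For a nonempty word $w$, define
$$T_w(X)=\sum_{\mathfrak m}(-1)^{|\mathfrak m|}\operatorname{Tr}X_{w\setminus\mathfrak m}.$$
Here $\mathfrak m$ runs over sets of disjoint pairs of cyclically adjacent positions carrying equal letters, and $w\setminus\mathfrak m$ is $w$ with those positions deleted. A word of length two has only one pair of positions. Set
$$\mathcal L(z)=\sum_{w\ne\emptyset}\frac{\operatorname{Tr}K_w(z)}{|w|}\,T_w(X).$$
By (K1), this is a formal power series in $1/z$. Only words with $|w|<(q+1)(n+1)$ contribute to the coefficient of $z^{-n}$.

### Diagrams

Take $k$ oriented polygons with $\ell_1,\dots,\ell_k\ge1$ numbered sides. A *diagram* is a partition of the sides into blocks, each of one of three kinds.

- A *ribbon* consists of two sides, glued with opposite orientations (*straight*) or with equal orientations (*twisted*).
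- An *off-diagonal defect* consists of $m\ge3$ sides glued into one edge, with specified relative orientations.
- A *diagonal defect* consists of $m\ge2$ sides, all of whose endpoints are identified.

The resulting classes of corners are the *vertices*. We require that an off-diagonal defect have two different end vertices, and that different defects have different sets of end vertices.

Let $S$, $v$ and $e$ be the numbers of sides, vertices and ribbons. Put
$$h=S/2-v,\qquad \mathrm{wt}=\prod_{\rm defects}m^{m/2}.$$

**Lemma 5.** Write words $w^1,\dots,w^k$ around the polygons. Then $\mathbb E\prod_iT_{w^i}(X)$ is the sum of
$$N^{-h}\,\omega\prod_{\text{twisted ribbons}}\theta_a$$
over diagrams in which every vertex has at least two corners and both sides of each ribbon carry the same letter $a$.

The factor $\omega$ depends only on the ensemble and on the lettered subdiagram formed by the defects. It equals $1$ if there are no defects, and $|\omega|\le C^S\mathrm{wt}$.

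*Proof.* Let $Z,Z'$ be centred Gaussian tuples, independent of each other and of $X$, each with covariance
$$\mathbb E\,Z_a(i,j)Z_b(k,l)=N^{-1}\delta_{ab}(\delta_{il}\delta_{jk}+\theta_a\delta_{ik}\delta_{jl}).$$
The bilinear covariance of $Z+iZ'$ is zero. So in the expectation of any polynomial in the entries, we may replace $X$ by $Z+\widehat X$, where $\widehat X=X+iZ'$. The entries of $\widehat X$ at different positions $\{i,j\}$ are independent and centred. Off the diagonal, all their bilinear second moments vanish as well.

Expand $\mathbb E\prod\operatorname{Tr}X_{w^i}$ in this way. Wick's formula pairs the $Z$ factors into ribbons. Grouping the $\widehat X$ factors by position gives the defects.

Let $\omega$ be the average, over labellings of the vertices by $1,\dots,N$, of the product over defects of the joint moments of the corresponding entries of $\sqrt N\widehat X$. A labelling contributes zero unless the defects occupy distinct positions of the prescribed kinds. There are $N^v$ labellings, and the normalization of the entries gives $N^{-S/2}$. Sub-Gaussianity gives the bound on $\omega$.

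A vertex has exactly one corner precisely when it is the common corner of two consecutive sides forming a straight ribbon. Summing over the diagrams that contain prescribed ribbons of this kind amounts to deleting their sides. The definition of $T_w$ is therefore the inclusion–exclusion formula that removes all such diagrams. ∎

**Lemma 6.** For $n\ge1$, $\ \mathcal M_n=n\,[z^{-n}]\,\mathcal L(z)$.

*Proof.* Put $Q=\sum K_a^2$. Applying $u\partial_u$ to $-\operatorname{Tr}\log(1-uK(X)+u^2Q)$ gives
$$\operatorname{Tr}\big[(uK(X)-2u^2Q)(1-uK(X)+u^2Q)^{-1}\big].$$
The coefficient of $u^\ell$ enumerates coverings of an $\ell$-cycle by monomers $K(X)$ and dimers $-Q$. The first factor is the piece covering position $1$. For $\ell=2$ the dimer is counted twice. Hence
$$-\operatorname{Tr}\log(1-K(X)+Q)=\mathcal L(z)-\tfrac N2\operatorname{Tr}Q.$$
For fixed $X$ and large $z$, the series converges at $u=1$ by (K1).

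By (K2), the two sides of the claimed identity differ by $Nc_n$, where $c_n$ is independent of $X$ and $N$. Take independent GOE matrices. Then $\mathbb E\mathcal M_n=o(N)$ by asymptotic freeness. Also $\mathbb ET_w=O(1)$ by Lemma 5, since its diagrams have $h\ge0$. Thus $c_n=0$. ∎

### Reduction

Call a vertex *bivalent* if it consists of exactly two ribbon ends. A connected component with only bivalent vertices is an annulus made of two polygons, or a Möbius band made of one.

Define the dual tuple $K_a^\dagger=\theta_aK_a^T$, and the following operators on $M_d(\mathbb C)$:
$$\mathcal T^+(z,z')Y=\sum_aK_a(z)YK_a(z'),\qquad \mathcal T^-(z,z')Y=\sum_aK_a(z)YK_a^\dagger(z'),\qquad \mathsf FY=Y^T.$$
By Cauchy–Schwarz, $\mathcal T^\pm$ has spectral radius at most $\sqrt{\rho(K(z))\rho(K(z'))}$.

Two $\ell$-gons form an annulus in $\ell$ straight ways and $\ell$ twisted ways. A $2\ell$-gon forms a Möbius band in one way. The total contributions of these components are therefore
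$$\mathcal O(z,z')=-\sum_\pm\operatorname{Tr}\log(1-\mathcal T^\pm(z,z')),\qquad \mathcal O(z)=-\tfrac12\operatorname{Tr}\big[\mathsf F\log(1-\mathcal T^-(z,z))\big].\tag{6}$$

In all other components, suppress the bivalent vertices. The result is a *reduced* diagram $\Gamma$: it has no bivalent vertex and no vertex with one corner. Define
$$\mathcal A_\Gamma=\prod_i\ell_i^{-1}\sum\ \omega\prod_{\rm twisted}\theta_w\ \prod_i\operatorname{Tr}K_{w(i)}(z_i).$$
The sum assigns a letter to each defect side and a nonempty word $w$ to each ribbon. The sides of a straight ribbon carry $w,\bar w$, and those of a twisted ribbon carry $w,w$. The word read around polygon $i$ is $w(i)$.

Subdividing a ribbon changes neither $h$ nor $\omega$. The reciprocal lengths of the original polygons become the reciprocal lengths of the reduced ones. To see this, count in two ways the diagrams having, on each polygon, one marked corner and one marked surviving corner. We obtain the identity of formal series
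$$\mathbb E\prod_{i=1}^k\mathcal L(z_i)=\sum\Big(\prod\mathcal O\Big)\,N^{-h(\Gamma)}\mathcal A_\Gamma.\tag{7}$$
The sum chooses disjoint pairs and singletons of $\{1,\dots,k\}$ for the factors (6), and a reduced diagram $\Gamma$, possibly empty, on the remaining polygons.

**Lemma 7.** Reduced diagrams on at most $k$ polygons satisfy the following.

1. $e\le3h$. Equality holds only if each component is either a trivalent diagram without defects, or a single defect with $e=h=0$.
2. $S\le12h+4k$.
3. $\sum_{h(\Gamma)=h}\mathrm{wt}(\Gamma)\le C_k^{h+1}(h+1)^h$.

*Proof.* At a vertex, let $c$ count corners, $o$ count ribbon ends, and $f$ count ends of defect sides. Then $2c=2o+f$, so $f$ is even. Either $f=0$ and $o\ge3$, or $f\ge4$. Summing over vertices,
$$h=\sum(c/2-1),\qquad 3h-e=\sum(o+3f/4-3).$$
Each term of the last sum is nonnegative. It vanishes only for $(o,f)=(3,0)$ or $(0,4)$. This proves part 1.

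The vertices with $c\ge3$ have at most $6h$ corners in total. A vertex with $c=2$ either belongs to a single-defect component with at most four sides, or is joined by a defect of size four to a vertex with $c'\ge3$ corners. The latter vertex has at most $c'/2$ such neighbours. This proves part 2.

For part 3, fix the polygon lengths and $h$. Since $v\le S/2$, each diagram has at least $(S/2)^v$ injective labellings of its vertices by $1,\dots,S$. A labelling produces closed walks in which every position that is used is used $m\ge2$ times.

Given the walks, each position supports at most one defect. Choosing the defect, the pairing of the other sides and the orientations gives total weight at most $4^mm^{m/2}$ at that position.

Let $\eta=C|g|\varepsilon$, where $g$ is standard Gaussian and, independently, $\varepsilon$ equals $2$ or $-1$ with probabilities $1/3$ and $2/3$. Then $\eta$ is centred and sub-Gaussian. For large $C$, it satisfies $\mathbb E\eta^m\ge4^mm^{m/2}$ for all $m\ge2$.

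Let $W$ be the symmetric $S\times S$ matrix with independent entries distributed as $\eta$. The standard net bound gives $\mathbb E\|W\|^S\le(C\sqrt S)^S$. Hence
$$(S/2)^v\sum\mathrm{wt}\le\mathbb E\prod_i\operatorname{Tr}W^{\ell_i}\le S^k(C\sqrt S)^S.$$
So $\sum\mathrm{wt}\le C^SS^{h+k}$. Sum over the polygon lengths using part 2. ∎

## 4. A uniform moment bound

**Proposition 8.** Let $n=\max_i n_i$. In the expansion of $\mathbb E\prod_{i\le k}\mathcal M_{n_i}$ given by (7), the terms with a given $h\in\frac12\mathbb Z_{\ge0}$ have total absolute value at most
$$C^{h+1}\Big(\frac{n^{3/2}}{N\sqrt{h+1}}\Big)^h.$$
In particular, $|\mathbb E\prod_i\mathcal M_{n_i}|\le C\exp(Cn^3/N^2)$. The constants depend only on $k,r,q,D,C_0$.

*Proof.* Let $\mathcal C$ be the boundary of the quadrilateral with vertices $1,i/2,-1/2,-i/2$, and put $\mathcal C_t=(1+t)\mathcal C$. For $t>0$ in any bounded range and $z\in\mathcal C_t$,
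$$\operatorname{dist}(z,[0,1])\ge ct,\qquad \mathfrak g(z)\ge c\sqrt t .$$
Also $n_i\oint_{\mathcal C_t}|z|^{n_i-1}|dz|\le Ce^{n_it}$. We extract coefficients by
$$n[z^{-n}]F=\frac n{2\pi i}\oint z^{n-1}F\,dz=-\frac1{2\pi i}\oint z^nF'\,dz.\tag{8}$$

The eigenvalues of $\mathcal T^\pm$ lie in the unit disc, and $\mathsf F$ commutes with $\mathcal T^-(z,z)$. So the functions (6) have imaginary parts bounded by $\pi d^2$. Their $z$-derivatives are therefore at most $C/\operatorname{dist}(z,[0,1])$. Use the last form of (8) in $z$, with contours $\mathcal C_{1/n_i}$. Each factor $\mathcal O$ then contributes $O(1)$.

Now let all variables of $\mathcal A_\Gamma$ lie on $\mathcal C_t$. Each polygon contributes a trace, so we may conjugate each $K(z_i)$ separately. By (K3), we may assume (2) with $\rho_*=1-c\sqrt t$.

Bound each trace by $d$ times the product of the norms of the matrices on its sides. A defect side contributes at most $r$. By Cauchy–Schwarz, a ribbon contributes at most $\sum_\ell d\rho_*^\ell\le Ct^{-1/2}$. Thus
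$$|\mathcal A_\Gamma|\le C^S\,\mathrm{wt}(\Gamma)\,t^{-e/2}.\tag{9}$$
The same estimate shows that $\mathcal A_\Gamma$ is holomorphic off $[0,1]$ in each variable.

Only diagrams with $h\le S/2\le Cn$ contribute to the coefficient, so we may take $t=(h+1)/n$. By Lemma 7, the total is at most
$$C^{h+1}N^{-h}(h+1)^h\big(n/(h+1)\big)^{3h/2}.$$
This is the first claim. Summing over $h$ gives the second. ∎

**Proof of the upper bounds in Theorem 1.** If $\operatorname{spec}p\subset[0,1]$ and $n$ is even, then
$$\mathbb P(\|P(X)\|>1+\delta)\le\big(DN+Ce^{Cn^3/N^2}\big)(1+\delta)^{-n}.$$
Taking $n$ within $2$ of $c'N\sqrt\delta$, with $c'$ small, gives $CNe^{-cN\delta^{3/2}}$.

For any nonzero self-adjoint $P$, apply this to $(\|p\|\pm P)/(2\|p\|)$. For general $P$, first pass to $\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$.

For the spectral inclusion, affine rescaling handles the two unbounded gaps. There are finitely many bounded gaps, by algebraicity [SS]. For a gap $(E_1,E_2)$, use $1-c(P-E_1)(P-E_2)$ with $c>0$ small. ∎

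## 5. The structure of a soft edge

Assume now that $1\in\operatorname{spec}p$ is a soft edge. By (3),
$$M(z)=M(\infty)+\int\frac{d\nu(x)}{z-x},\tag{10}$$
where $\nu$ is a positive matrix-valued measure dominated by $C\mu$.

As $z\downarrow1$, $G(z)$ converges in $L^1(\tau)$. In this section $G,M,K$ denote the limits. Equations (4) and (5) remain valid, so $M$ is Hermitian and invertible. Also $\rho(K)\le1$ by continuity.

Regard $V=\mathbb C^d$ as a module over the $K_a$. They are self-adjoint for the nondegenerate Hermitian form
$$[x,y]=x^*M^{-1}y .$$
In this section, orthogonality refers to this form. Call a module *subcritical* if $\rho<1$, and *critical* if $\rho=1$. For a block triangular tuple, $\rho$ is the maximum over the diagonal blocks.

Write $\Psi(Y)=\sum K_aYK_a$. This map is symmetric for the bilinear form $\operatorname{Tr}(YY')$.

The next lemma is standard Perron–Frobenius theory [EH], in a form familiar from the theory of matrix product states.

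**Lemma 9.** Let $W,W'$ be simple critical modules, with tuples $K,K'$ that are self-adjoint for nondegenerate Hermitian forms with matrices $F,F'$. Then $\sup_\ell|K|_\ell<\infty$.

The solution space of $\sum K_aYK'_a=Y$ has dimension one if $W\cong W'$, and is zero otherwise. For $W'=W$, it is spanned by $H=BF$ with $B>0$.

*Proof.* The positive map $\Phi$ has a nonzero fixed point $B\ge0$. Its range is invariant, so $B>0$. After changes of basis, $\sum K_aK_a^*=1$ and $\sum K_a'K_a'^*=1$. This proves boundedness.

The equation says that $Y_1=YF'^{-1}$ satisfies $Y_1=\sum K_aY_1K_a'^*$. Suppose $\|Y_1\|=1$, and let $\|Y_1x\|=\|x\|$. Then equality holds throughout
$$\|Y_1x\|^2\le\textstyle\sum_a\|Y_1K_a'^*x\|^2\le\|x\|^2.$$
So these $x$ form a subspace invariant under the $K_a'^*$, and on it $Y_1K_a'^*=K_a^*Y_1$. By simplicity it is the whole space. Schur's lemma finishes the proof. ∎

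The matrix $H$ is similar to the Hermitian matrix $B^{1/2}FB^{1/2}$. Scale $B$ so that $\operatorname{Tr}H^2=1$, and set
$$\sigma=\operatorname{Tr}H^3\in\mathbb R.$$
On $\operatorname{End}W$, the spectral projection of $\Psi$ at $1$ is $Y\mapsto H\operatorname{Tr}(HY)$.

Let $V_0=\{y:\sum_w\|K_wy\|^2<\infty\}$, the largest subcritical submodule. Put
$$V_+=V_0^\perp,\qquad V_-=V_0\cap V_+,\qquad \overline V=V_+/V_- .$$
The module $V_-$ is subcritical. So is $V/V_+$, which the form identifies with the antidual of $V_0$. The induced form on $\overline V$ is nondegenerate.

**Lemma 10.** The module $\overline V$ is nonzero. It is an orthogonal sum $\bigoplus_jW_j\otimes\mathbb C^{m_j}$ with form $\bigoplus_jF_j\otimes I$, where the $W_j$ are pairwise non-isomorphic simple critical modules. Moreover, every $\sigma_j$ is positive.

*Proof.* Let $U_w$ be the polynomial in $s$ with $U_we_\emptyset=e_w$. These form an orthonormal basis of $L^2(\tau)$, and $U_w^*=U_{\bar w}$.

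By (4), the element $g_{xy}=x^*M^{-1}GM^{-1}y\in L^1$ has coefficients $[x,K_wy]$ against this basis. By (3),
$$g_{xy}=g^0_{xy}+\psi_x^*\psi_y,\qquad \psi_y=(1-p)^{-1/2}b^*RM^{-1}y,\tag{11}$$
where $g^0_{xy}$ is bounded and the column $\psi_y$ has entries in $L^2$.

*Step 1: isotropic submodules are subcritical.* Let $y$ belong to a submodule on which the form vanishes. All coefficients of $g_{yy}$ vanish, so $g_{yy}=0$. By (11), $\psi_y$ is bounded. Hence $g_{xy}\in L^2$ for every $x$, which means that $y\in V_0$.

*Step 2: decomposition.* An isotropic submodule of $\overline V$ lifts to an isotropic submodule of $V_+$. By Step 1 it is zero. So every submodule $W\subset\overline V$ satisfies $W\cap W^\perp=0$, and $\overline V$ is an orthogonal sum of simple modules.

Each summand is critical, because the preimage of a subcritical one would lie in $V_0$. By Schur's lemma, isomorphic summands can be identified so that their forms agree up to sign. Opposite signs would make the diagonal isotropic, so the signs agree.

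If $\overline V=0$, then $\rho(K)<1$. Both factors on the right of (5) are then invertible, and hence so is $1-p$. This is a contradiction.

*Step 3: the sign of $\sigma$.* Take $y\ne0$ in a simple summand $W$, and lift it to $V_+$. Put $g=g_{yy}$ and $c_w=[y,K_wy]$. For $u=1-\delta\in(0,1)$, define
$$f=\sum_wu^{|w|}c_wU_w .$$
This is self-adjoint. It is bounded, by Bożejko's inequality $\|\sum_{|w|=\ell}c_wU_w\|\le(\ell+1)(\sum_{|w|=\ell}|c_w|^2)^{1/2}$ [Bo].

On $W$, put $Y_0=yy^*F$ and $\lambda=\operatorname{Tr}(HY_0)=y^*FBFy>0$. Then
$$Z_u:=(1-u\Psi)^{-1}Y_0=\lambda H/\delta+O(1).$$
By the free Wick formula, $\tau(U_{v_1}U_{v_2}U_{v_3})$ equals $1$ if $(v_1,v_2,v_3)=(\bar w_3w_1,\bar w_1w_2,\bar w_2w_3)$ for some words $w_1,w_2,w_3$, and equals $0$ otherwise. Therefore
$$\tau(gf)=\operatorname{Tr}(Y_0Z_u)=\lambda^2/\delta+O(1),\qquad \tau(f^2)=O(1/\delta),$$
$$\tau(gf^2)=\operatorname{Tr}(Z_uZ_{u^2}Z_u)=\frac{\lambda^3\sigma}{2\delta^3}+O(\delta^{-2}).$$

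Suppose $\sigma\le0$. By (11), the positive element $\phi=\psi_y^*\psi_y\in L^1$ satisfies $\tau(\phi f^2)\le C\delta^{-2}$. Put $\phi_T=\phi1_{\{\phi>T\}}$. Cauchy–Schwarz gives
$$\tau(gf)\le(C+T)\,\tau(f^2)^{1/2}+\tau(\phi_T)^{1/2}\tau(\phi f^2)^{1/2}.$$
Multiply by $\delta$, let $\delta\to0$, and then let $T\to\infty$. We obtain $\lambda^2\le0$, a contradiction. ∎

The tuple $K$ is block triangular with diagonal blocks $V_-$, $\overline V$ and $V/V_+$. The sequences $|\cdot|_\ell$ for these blocks are summable, bounded and summable, respectively. Expanding a product according to where it changes blocks bounds $|K|_\ell$ by convolutions of these sequences. Hence $\sup_\ell|K|_\ell<\infty$.

It follows that $\Psi=\mathcal T^+(1,1)$ and $\mathcal T^-(1,1)$ are power bounded. So the eigenvalue $1$, when present, is semisimple.

We use first-order perturbation theory in the following form. Let $\mathcal T=\mathcal T_0-\epsilon\mathcal T_1+o(\epsilon)$, where $1$ is a semisimple eigenvalue of $\mathcal T_0$ with spectral projection $\Pi$. The eigenvalues of $\mathcal T$ near $1$ are $1-\epsilon\lambda+o(\epsilon)$, where $\lambda$ runs over the spectrum of $\Pi\mathcal T_1\Pi$ on the range of $\Pi$. If no $\lambda$ vanishes, then
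$$\epsilon(1-\mathcal T)^{-1}\to(\Pi\mathcal T_1\Pi)^{-1}\Pi.\tag{12}$$

For example, on a simple critical module, the map $Y\mapsto\sum(1-xH)K_aY(1-x'H)K_a$ has exactly one eigenvalue near $1$. It equals
$$1-\sigma(x+x')+o(|x|+|x'|).\tag{13}$$

**Proposition 11.** At a soft edge the following holds.

**(K4)** We have $\sup_\ell|K|_\ell<\infty$. There is a matrix $\mathsf H$ such that, locally uniformly in $\zeta\in\mathbb C\setminus(-\infty,0]$,
$$K_a(1+\epsilon^2\zeta)=(1-\epsilon\sqrt\zeta\,\mathsf H)K_a+o(\epsilon)\qquad(\epsilon\downarrow0).$$
The matrices $K_a$ and $\mathsf H$ are simultaneously block triangular. Each diagonal block is either subcritical or a simple critical module $W_\alpha$ as in Lemma 9, and at least one is critical. On $W_\alpha$, $\mathsf H$ acts as $\kappa_\alpha H_\alpha$, with $\kappa_\alpha>0$ and $\sigma_\alpha>0$.

Moreover, with $\gamma_\alpha=\sigma_\alpha^{1/3}\kappa_\alpha$,
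$$\mu([1-x,1])\sim\frac2{3\pi}\sum_\alpha\gamma_\alpha^3\,x^{3/2},\qquad \int x^nd\mu\sim\frac1{2\sqrt\pi}\sum_\alpha\gamma_\alpha^3\,n^{-3/2}.\tag{14}$$

*Proof.* Write $M(z)=(1-\Delta)M$ and $t=1-1/z$, first for real $z>1$. Subtracting the equations (4) at $z$ and at $1$ gives
$$(1-\Psi)\Delta+\Delta^2(1-\Delta)^{-1}=t\,MJ.\tag{15}$$
Let $\Pi$ be the spectral projection of $\Psi$ at $1$. It is the Cesàro limit of the powers of $\Psi$. Since $\Delta\to0$,
$$\Delta=\Pi\Delta+O(t+\|\Delta\|^2),\qquad \Pi(\Delta^2)=t\,\Pi(MJ)+O(\|\Delta\|^3).\tag{16}$$

A fixed point of $\Psi$ satisfies $Y=\sum_{|w|=\ell}K_wYK_{\bar w}$ for every $\ell$. Letting $\ell\to\infty$ and using Cauchy–Schwarz shows that $YV_0=0$ and $YV\subset V_+$.

The operators that vanish on $V_-$ and have range in $V_+$ form a $\Psi$-invariant algebra. It maps onto $\operatorname{End}\overline V$; write this map as $Y\mapsto\overline Y$. Its kernel is filtered by spaces of maps with a subcritical source or target, so $\Psi$ has spectral radius less than $1$ there. Hence the map is a bijection on fixed points. By Lemma 9,
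$$\overline{\Pi\Delta}=\bigoplus_jH_j\otimes\Theta_j,\qquad \overline{\Pi(MJ)}=\bigoplus_jH_j\otimes J_j .$$

By (10), $\Delta M\ge0$. Since $\Psi(Y)M=\Phi(YM)$, also $(\Pi\Delta)M\ge0$. Thus $\Pi\Delta$ is a sum of operators $y[y,\cdot\,]$ with $y\in V_+$. Passing to $\overline V$ gives $B_j\otimes\Theta_j\ge0$, so $\Theta_j\ge0$.

Equation (16) now gives $\|\Delta\|=O(t+\max_j\|\Theta_j\|)$ and
$$\sigma_j\Theta_j^2=tJ_j+O(\|\Delta\|^3+t\|\Delta\|+t^2).$$
Since $\sigma_j>0$ and $\Theta_j\ge0$, we first get $\Delta=O(\sqrt t)$, and then $\Theta_j/\sqrt t\to(J_j/\sigma_j)^{1/2}$. So $\Delta/\sqrt t$ converges to a fixed point $\mathsf H$ of $\Psi$. Diagonalizing the $J_j$ gives the stated block form, with $\kappa_\alpha\ge0$.

For $\zeta$ in a compact subset of the slit plane, (10) gives
$$\|M-M(1+\epsilon^2\zeta)\|\le C\operatorname{Tr}(M-M(1+\epsilon^2))=O(\epsilon).$$
Vitali's theorem therefore extends the expansion to complex $\zeta$.

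By (13), $\mathcal T^+(1+\epsilon^2,1+\epsilon^2)$ has an eigenvalue $1-2\epsilon\sigma_\alpha\kappa_\alpha+o(\epsilon)$. By (K3), its spectral radius is at most $1-c\epsilon$. Hence $\kappa_\alpha>0$.

Finally, multiply (15) by $\mathsf H$, take the trace, and divide by $t$. In the limit,
$$\operatorname{Tr}(\mathsf HMJ)=\operatorname{Tr}\mathsf H^3=\textstyle\sum_\alpha\gamma_\alpha^3.$$
By (3), $\operatorname{Tr}(JM(z))=z^2\int(z-x)^{-1}d\mu-Dz$. Differentiating the expansion in $\zeta$ gives
$$\int\frac{d\mu(x)}{(z-x)^2}\sim\frac12\sum_\alpha\gamma_\alpha^3\,(z-1)^{-1/2}\qquad(z\downarrow1).$$
Karamata's Tauberian theorem yields (14). ∎

## 6. The scaling limit

Let $W^\dagger$ be the module given by the dual tuple $K^\dagger$. It satisfies the hypotheses of Lemma 9 with form $(F^T)^{-1}$, and its normalized fixed point is $H^T$. Note that $H$ is determined by
$$\Psi H=H,\qquad \operatorname{Tr}H^2=1,\qquad \operatorname{Tr}H^3>0.$$

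Put $\alpha$ and $\alpha'$ in the same *class* if $W_{\alpha'}$ is isomorphic to $W_\alpha$ or to $W_\alpha^\dagger$. Each class has a *type* $\chi$.

- If $W\not\cong W^\dagger$, set $\chi=0$.
- Otherwise $K_a^\dagger=UK_aU^{-1}$ for some $U$. Schur's lemma gives $U^T=\chi U$ with $\chi=\pm1$. In this case $H^T=UHU^{-1}$.

The classes, their types and the numbers $\gamma_\alpha$ are the *edge data*.

**Proposition 12.** Assume (K1)–(K4). If $n_i/N^{2/3}\to u_i\in(0,\infty)$, then $\mathbb E\prod_i\mathcal M_{n_i}$ converges. The limit depends only on the $u_i$ and the edge data. It is unchanged under $(u,\gamma)\mapsto(\lambda^2u,\lambda\gamma)$ for $\lambda>0$.

*Proof.* By Proposition 8, we may take the limit in (7) term by term. Put $\epsilon=N^{-1/3}$, use the contour $\mathcal C_{\epsilon^2}$, and write $z_i=1+\epsilon^2\zeta_i$.

The two far sides of the contour contribute exponentially little. The two near sides lie on fixed rays from $\zeta=1$, on which $|z^{n_i}|\le Ce^{-c|\zeta|}$. By (9), $N^{-h}|\mathcal A_\Gamma|\le C_\Gamma\epsilon^{3h-e}$. Also $|\partial_\zeta\mathcal O|\le C$. So dominated convergence applies, and (8) becomes
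$$F\mapsto\frac u{2\pi i}\int e^{u\zeta}F(\zeta)\,d\zeta,$$
or its integrated-by-parts form. It remains to find the pointwise limits.

*Defects disappear.* Diagrams with $e<3h$ contribute zero. Suppose instead that $\Gamma$ has a single-defect component with $e=h=0$. Fix the letters on the defects. Then $\omega$ is a bounded number independent of $\zeta$, and the rest factors over components. The factor of the single-defect component tends to a constant, whose contour integral is zero.

By Lemma 7, only trivalent diagrams without defects remain. Their amplitudes factor over components, so it suffices to treat connected ones.

*Passage to diagonal blocks.* Put $\widetilde K_a=(1-\epsilon\sqrt\zeta\,\mathsf H)K_a$. The operators $\mathcal T^\pm$ built from $\widetilde K$ are block triangular, with diagonal blocks indexed by pairs of diagonal blocks of $K$.

By Lemma 9, an eigenvalue tends to $1$ only for a critical pair with $W_\alpha\cong W_{\alpha'}$ in the case of $\mathcal T^+$, or $W_\alpha\cong W_{\alpha'}^\dagger$ in the case of $\mathcal T^-$. The dual of $(1-xH)K$ is conjugate to $(1-xH^T)K^\dagger$ by a matrix $1+O(x)$. So in both cases (13) shows that this eigenvalue is $1-\epsilon\lambda_{\alpha\alpha'}+o(\epsilon)$, where
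$$\lambda_{\alpha\alpha'}=\sigma\big(\kappa_\alpha\sqrt\zeta+\kappa_{\alpha'}\sqrt{\zeta'}\big)\ne0 .$$

By (12), $\epsilon(1-\mathcal T^\pm)^{-1}$ converges, with the same limit for $K(z)$ as for $\widetilde K$. The same is true of $\epsilon^{-1}\partial_\zeta\mathcal T^\pm$. The sum over words on a ribbon is the tensor of $\mathcal T^\pm(1-\mathcal T^\pm)^{-1}$. We may therefore replace $K(z)$ by $\widetilde K$ throughout.

Traces of products of block triangular matrices involve only diagonal blocks. So the amplitude becomes a sum over assignments of one diagonal block to each polygon. An assignment survives only if every ribbon contributes a factor of order $\epsilon^{-1}$. By connectedness, all assigned blocks are then critical and belong to one class.

*Evaluation within a class.* We have $\operatorname{Tr}K_w=\theta_w\operatorname{Tr}K^\dagger_{\bar w}$. Hence reversing a polygon and replacing its tuple by the dual preserves the amplitude. Reversal permutes the connected trivalent diagrams with given $h$. In the sum over these diagrams, we may thus assume that all modules in the class are the same module $W$.

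The spectral projection $Y\mapsto H\operatorname{Tr}(HY)$ gives the ribbon limits
$$\epsilon\sum_w(\widetilde K_w)_{ij}(\widetilde K'_{\bar w})_{kl}\to\frac{H_{il}H_{kj}}{\lambda_{\alpha\alpha'}},\qquad \epsilon\sum_w\theta_w(\widetilde K_w)_{ij}(\widetilde K'_w)_{kl}\to\chi\,\frac{(HU^{-1})_{ik}(UH)_{jl}}{\lambda_{\alpha\alpha'}}.$$
The second limit is zero if $\chi=0$. Otherwise it follows from the first and $\theta_wK_w=U^{-1}K_{\bar w}^TU$.

Each ribbon thus splits into one matrix at each end. Use
$$H^T=UHU^{-1},\qquad (HU^{-1})^T=\chi HU^{-1},\qquad (UH)^T=\chi UH.$$
Every corner joins the end of one side to the start of the next. So the factors $U$ and $U^{-1}$ cancel as one goes around a vertex. What remains at each vertex is $\operatorname{Tr}H^3=\sigma$.

The total extra factor $\mathrm{sgn}_\chi(\Gamma)$ depends only on $\chi$ and $\Gamma$. It is $1$ for $\chi=1$, and a sign for $\chi=-1$. For $\chi=0$, it is the indicator that no ribbon is twisted.

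Since $v=2e/3$, the powers of $\sigma$ are absorbed into the $\gamma_\alpha$. For given $h$, the class contributes
$$\sum_\Gamma\frac{\mathrm{sgn}_\chi(\Gamma)}{\prod_i\ell_i}\ \sum_{(\alpha_i)\text{ in the class}}\ \prod_{\text{ribbons}}\frac1{\gamma_{\alpha_i}\sqrt{\zeta_i}+\gamma_{\alpha_{i'}}\sqrt{\zeta_{i'}}},\tag{17}$$
where $i,i'$ are the polygons on the two sides of the ribbon.

*Annuli and Möbius bands.* The eigenvalues found above give
$$\partial_\zeta\mathcal O(z,z')\to-\sum_{\rm classes}(1+|\chi|)\sum_{\alpha,\alpha'\text{ in the class}}\partial_\zeta\log\big(\gamma_\alpha\sqrt\zeta+\gamma_{\alpha'}\sqrt{\zeta'}\big).$$
In the Möbius term, only the diagonal pairs $(\alpha,\alpha)$ contribute to the trace. When $\chi\ne0$, the fixed vector of $\mathcal T^-$ is $HU^{-1}$, and $\mathsf F$ acts on it by $\chi$. Hence
$$\partial_\zeta\mathcal O(z)\to-\frac1{4\zeta}\sum_\alpha\chi_\alpha .$$

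All these limits depend only on the edge data. The scaling property follows by a change of variables. ∎

### Proof of Theorem 2

Put $f(x)=1-c(x-E)(x-E')$ with $c>0$ small. Then $\operatorname{spec}f(p)\subset[0,1]$, and $1$ is a soft edge of $f(p)$. Also $f'(E)>0$, and $E$ is the only point of $\operatorname{spec}p$ where $f=1$. By the spectral inclusion in Theorem 1, it suffices to prove the theorem for $f(P)$ at $1$. We therefore return to the normalized setting.

Set $c_\alpha=\gamma_\alpha^{-2}$, and let $j(\alpha)$ be the class of $\alpha$. Set $\beta_j=1,2,4$ for $\chi_j=1,0,-1$ respectively. Part 1 is (14).

*A Gaussian model with the same data.* For each class $j$, take an independent ensemble $\mathsf X_j=\sum_aA_a^j\otimes X_a$ from (1), with parameter $\beta_j$. Different classes use disjoint sets of variables. The coefficient size $d_j$ is $1$, $1$ or $2$, and $\sum_a(A_a^j)^2=1$.

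For $0<b_\alpha\le1/4$, consider
$$P_0=\bigoplus_\alpha\big(1+b_\alpha(\mathsf X_{j(\alpha)}-2)\big),\qquad K_a^0(z)=\bigoplus_\alpha m\Big(2+\frac{z-1}{b_\alpha}\Big)A_a^{j(\alpha)},$$
where $m(y)=(y-\sqrt{y^2-4})/2$.

This tuple satisfies (K1)–(K4). Indeed, (K2) follows from $1+m^2=my$, and (K3) from the Schwarz lemma. For (K4), use $m(2+t)=1-\sqrt t+O(t)$. It gives $H_\alpha=d_j^{-1/2}I$ and $\gamma_\alpha=d_j^{1/3}b_\alpha^{-1/2}$. The semicircle law gives (14).

The three ensembles have types $1,0,-1$. For the GOE, take $U=1$. For the GUE, the tuples $(1,1)/\sqrt2$ and $(1,-1)/\sqrt2$ are not isomorphic. For the GSE, take $U=\varsigma_2$, which is antisymmetric.

Up to a common rescaling of the $\gamma_\alpha$, we can choose the $b_\alpha$ so that $P_0$ has the same edge data as $P$. That rescaling is harmless, by (14) and Proposition 12. By the definition of $\mathrm{Ai}_\beta$, the edge process of $P_0$ converges to $\bigcup_\alpha\gamma_\alpha^{-2}\Xi_{j(\alpha)}$.

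*Convergence of point processes.* Let $\Xi_N$ consist of the points $N^{2/3}\log|\lambda|$, where $\lambda$ runs over the nonzero eigenvalues. For even $n$,
$$\operatorname{Tr}P(X)^n=\int e^{(n/N^{2/3})x}\,d\Xi_N(x).$$
By Proposition 12 and (14), the Laplace transforms of the moment measures $\mathbb E\,\Xi_N^{\otimes k}$ converge on $(0,\infty)^k$. The limits are the same for $P$ and $P_0$. Rounding to even $n$ is harmless: for $u'<u<u''$ and $u_N\to u$,
$$|e^{ux}-e^{u_Nx}|\le C|u-u_N|(e^{u'x}+e^{u''x}).$$

By the continuity theorem, the moment measures converge vaguely to the same limits. For $P_0$, convergence in law and bounded moments identify these limits as the moment measures of $\Xi$.

The correlation functions of the distinct points of $\mathrm{Ai}_\beta$ are determinants or Pfaffians of locally bounded kernels [AGZ]. By Hadamard's inequality, counts in compact sets have exponential moments. So $\Xi$ is determined by its moment measures, and $\Xi_N\Rightarrow\Xi$.

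The bound on the first Laplace transform prevents points from escaping to $+\infty$. Thus the $k$ largest points converge. Theorem 1 excludes eigenvalues below $-1/2$, and $\log\lambda\sim\lambda-1$ near $1$. This proves part 2.

For complex Wigner matrices, linearize first and then substitute $(x'+x'')/\sqrt2$. The two variables have equal matrices $K_a$ and opposite signs. Hence $\mathcal T^-=0$, and every class has $\chi=0$. ∎

### Proof of the lower bound in Theorem 1

By the reductions in Section 4, it suffices to show $\lambda_{\max}(P(X))\ge1-O_{\mathbb P}(N^{-2/3})$ when $1\in\operatorname{spec}p\subset[0,1]$. If the edge is soft, use Theorem 2.

Otherwise the Cauchy transform of $\mu$ is algebraic and unbounded at $1$. So it is asymptotic to $c(z-1)^{-a}$ for some $0<a\le1$. Karamata's theorem gives $\int x^nd\mu\sim c'n^{a-1}$.

For even $n\sim N^{2/3}$, we have $N\int x^nd\mu\to\infty$. By Proposition 8, $\mathcal M_n$ and $\mathcal M_{2n}$ are bounded in $L^2$. Hence, in probability,
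$$\|P(X)\|^n\ge\frac{\operatorname{Tr}P(X)^{2n}}{\operatorname{Tr}P(X)^n}\longrightarrow2^{a-1}.$$
The smallest eigenvalue is at least $-o_{\mathbb P}(1)$, so the claim follows. ∎

## 7. Irreducible polynomials

We use the following results of Helton, Klep and Volčič [HKV, Section 2]. Let $f$ be a square matrix polynomial whose determinant is not identically zero on matrices of some size. Regard $\det f(Y)$ as a polynomial in the entries of a tuple $Y$ of $n\times n$ matrices. Then:

- $f$ is non-invertible if and only if $\det f(Y)$ is nonconstant for all large $n$;
- $f$ is irreducible if and only if $\det f(Y)$ is irreducible for all large $n$.

To prove Theorem 3, rescale affinely so that $E=1$ and $\operatorname{spec}p\subset[0,1]$. Then $\det L(1;Y)$ is irreducible for all large $n$.

### The edge is soft

We show that an unbounded $M(z)$ would force $\det L(1;Y)$ to factor. Here orthogonality is Euclidean, and all limits are taken as $z\downarrow1$.

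**Monotone families.** Let $B(z)$ be Hermitian and increasing as $z\downarrow1$. The vectors $x$ with $x^*B(z)x$ bounded form a subspace $\mathcal U$. In blocks relative to $\mathcal U$ and $\mathcal U^\perp$,
$$B_{\mathcal{UU}}\to B^0,\qquad B_{\perp\perp}\to+\infty,\qquad B_{\perp\perp}^{-1/2}B_{\perp\mathcal U}\to0.\tag{18}$$
The second limit is uniform on the unit sphere, by Dini's theorem. For the third, apply Cauchy–Schwarz to $B(z)-B(z_0)\ge0$. Its $\mathcal{UU}$ block is small when $z_0$ is near $1$.

Two consequences follow.

- Every $y\in\mathcal U^\perp$ is a limit of vectors $Bx_z$ with $x_z\to0$. Take $x_z=B_{\perp\perp}^{-1}y$.
- If $y_z\to y$ and $By_z\to0$, then $y\in\mathcal U$ and $B^0y=0$. Indeed, the $\perp$ row gives $B_{\perp\perp}^{1/2}(y_z)_\perp\to0$, and then the $\mathcal U$ row gives $B^0y=0$.

**A zero block.** Put $\Omega=M(z)^{-1}$. By (3) and (4), both $M$ and $-\Omega$ increase as $z\downarrow1$. Let $\mathcal U$ and $\mathcal U'$ be their subspaces of boundedness. Let $M^0$ and $\Omega^0$ be the limits of $M$ and $\Omega$ on them. Put
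$$\mathcal V_1=\mathcal U^\perp,\qquad \mathcal V_2=\mathcal U\cap\mathcal U',\qquad \mathcal V_3=\mathcal U'^\perp,\qquad d_i=\dim\mathcal V_i .$$
The two consequences show that $\mathcal V_1\subset\ker\Omega^0\subset\mathcal U'$ and $\mathcal V_3\subset\ker M^0\subset\mathcal U$. So $\mathbb C^d$ is the orthogonal sum of the $\mathcal V_i$. We use block notation for this decomposition.

By (4), $x\in\mathcal U'$ exactly when $A_ax\in\mathcal U$ for all $a\ge1$. Hence the $11$ and $12$ blocks of these $A_a$ vanish. Take the limit of the same blocks in (4), using $\Omega^0\mathcal V_1=0$ and $M^0\mathcal V_3=0$. This shows that they vanish for $A_0-J$ too. Therefore
$$L(1;x)=\begin{pmatrix}0&0&L_{13}\\0&L_{22}&L_{23}\\L_{31}&L_{32}&L_{33}\end{pmatrix}.\tag{19}$$
Its determinant is not identically zero, so $d_1\le d_3$.

**The reverse inequality.** We have $\Omega-\Omega^0\ge0$ on $\mathcal U'$ and $M^0-M\ge0$ on $\mathcal U$. Both differences tend to zero. Hence
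$$\Omega_{11}\ge0,\quad M_{33}\le0,\quad \Omega_{12}=\Omega_{11}^{1/2}\,o(1),\quad M_{32}=|M_{33}|^{1/2}\,o(1).$$
Put $a_1=\operatorname{Tr}(\Omega_{11}M_{11})$ and $a_3=\operatorname{Tr}(M_{33}\Omega_{33})$. Both are nonnegative near $1$.

Compare the traces of $(\Omega M)_{11}=I$ and $(M\Omega)_{33}=I$. The terms $\operatorname{Tr}(\Omega_{13}M_{31})$ cancel, and (18) gives
$$d_1-d_3=a_1-a_3+o(\sqrt{a_1})+o(\sqrt{a_3}).\tag{20}$$

By (4), (18) and (19), as quadratic forms,
$$\Omega_{11}=(1-1/z)J_{11}+\sum_a(A_a)_{13}|M_{33}|(A_a)_{31},\qquad -\Omega_{33}=(1+o(1))\sum_a(A_a)_{31}M_{11}(A_a)_{13}.$$
Thus $a_3\le(1+o(1))a_1$.

To bound $a_1$, consider the Schur complement
$$\Omega'=\Omega_{\mathcal U'\mathcal U'}-\Omega_{\mathcal U'3}\Omega_{33}^{-1}\Omega_{3\,\mathcal U'}=(M_{\mathcal U'\mathcal U'})^{-1}.$$
It is bounded by (18). Since $\Omega_{33}<0$, block inversion gives
$$\Omega_{11}\le\Omega'_{11}=M_{11}^{-1}+M_{11}^{-1}M_{12}\Omega'_{22}M_{21}M_{11}^{-1}=(1+o(1))M_{11}^{-1}.$$
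So $a_1$ is bounded. Now (20) gives $d_1\ge d_3$, and hence $d_1=d_3$.

**Boundedness of $M$.** By (19),
$$\det L(1;Y)=\pm\det L_{13}(Y)\,\det L_{22}(Y)\,\det L_{31}(Y).$$
Since $L_{31}=L_{13}^*$, irreducibility forces both to have polynomial inverses.

By (3), the operator $L(1;s)G(z)=1-(1-1/z)JG(z)$ is bounded in norm, uniformly in $z$. Its first block row shows that the third block row of $G(z)$ is uniformly bounded.

The block $G_{22}(z)$ is bounded below and has bounded trace, so it is bounded in $L^1$. The third block row of $L(1;s)G(z)$ then bounds first $G_{12}$, and next $G_{11}$, in $L^1$. So $M_{11}$ is bounded, which forces $\mathcal V_1=0$.

Thus $M(z)$ is bounded. Since $\operatorname{Tr}(JM(z))=z^2\int(z-x)^{-1}d\mu-Dz$, the edge is soft.

### There is only one critical block

By (5) and block triangularity, $\det L(1;Y)$ is divisible by the product over $\alpha$ of $\det\mathsf L_\alpha(Y)$, where
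$$\mathsf L_\alpha(x)=1-K^\alpha(x)+\textstyle\sum_a(K_a^\alpha)^2$$
and $K^\alpha$ is the tuple of $W_\alpha$.

No $\mathsf L_\alpha$ has a polynomial inverse. Indeed, the factorization in (5) gives, as an identity of formal series,
$$\mathsf L_\alpha(s)\sum_wK_w^\alpha\otimes e_w=1\otimes e_\emptyset .$$
A polynomial inverse would make this sum finite, contradicting $\rho(K^\alpha)=1$.

So each $\det\mathsf L_\alpha(Y)$ is nonconstant for large $n$. Irreducibility leaves exactly one $\alpha$. Theorem 2 now gives the Tracy–Widom limit, with $\beta=2$ for complex Wigner matrices.

If all $\theta_a=1$ and $P$ has real coefficients, then $K$, $M$ and $\overline V=W_\alpha$ are defined over $\mathbb R$. The matrix $F$ is real symmetric, and $K_a^T=FK_aF^{-1}$ on $W_\alpha$. Hence $\chi=1$ and $\beta=1$. This proves Theorem 3. ∎
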